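\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\map}{\mathit{map}}
\newcommand{\Cone}{\mathrm{Cone}}
\newcommand{\Tw}{\mathrm{Tw}\,}
\newcommand{\Lag}{\mathit{Lag}^{\rightarrow}}
\newcommand{\tG}{\widetilde{\Gamma}}
\renewcommand{\hom}{\mathit{hom}}
\newcommand{\sub}{\par\medskip\noindent\stepcounter{subsection}%
(\textsc{\thesection\alph{subsection}})\ }

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

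\title{Which exceptional collections come from vanishing cycles?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Seidel's theorem assigns a mutation class of directed $A_\infty$-categories to
each Hurwitz class of vanishing cycles. We show that over $\Q$ every mutation
class arises, already from Fermat cubic singularities, and that over $\Z/p$ this
holds precisely for three or fewer objects. We also show that the mutation class
is a strictly finer invariant than the derived category.
\end{abstract}
\maketitle

\section{Introduction}

This paper is about the converse of Seidel's theorem on vanishing cycles and
mutation. In \cite{S1}, an ordered family of graded Lagrangian spheres in an exact
symplectic manifold is given a directed Fukaya category, and Hurwitz moves of the
family are shown to act on that category by mutations. The result is a pair of maps
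\begin{equation}\label{eq:maps}
\{\text{Hurwitz classes}\}\longrightarrow
\{\text{mutation classes}\}\longrightarrow
\{\text{derived categories}\},
\end{equation}
whose composition is Seidel's invariant of exact Morse (or Lefschetz) fibrations
over the disc. Full foundations, over any field, were supplied in \cite{S2}. One is
left to ask which categories occur, and whether the second map forgets anything.
The answers to the first question known to me concern particular families: mirrors
of specific varieties and singularities \cite{AKO,FU}, linear quivers with relations
\cite{Su}, and gentle algebras attached to branched covers \cite{CHS}.

Our main result, Theorem \ref{th:main}, settles that question in characteristic
zero. A directed $A_\infty$-category is a directed Fukaya category if and only if
it is defined over $\Q$. It then comes from part of a distinguished basis of the
singularity $z_0^3+\dots+z_n^3$, for every large $n$. In particular, with rational
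coefficients the first map in \eqref{eq:maps} is onto. Over $\F_p=\Z/p$, which
includes the field used in \cite{S1}, it is onto for collections of length at most
three and for no greater length. Over any field, its image contains every category
which lifts to the sphere spectrum.

The proof has an algebraic and a geometric half. First we show that the categories
which lift to spectra are exactly those obtained from finite posets by mutating and
deleting objects. Then we realize each poset by Lagrangian spheres, and Seidel's
theorem turns the mutations into Dehn twists. Adding one object at a time is the
strategy of Orlov's theorem \cite{O}, which embeds any enhanced category with a full
exceptional collection into the derived category of a smooth projective variety.
Posets have been realized by noncompact Lagrangians in \cite{GPS}, and subcomplexes
have been used to prescribe Floer cohomology in \cite{LS}. The obstruction in
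characteristic $p$ uses the classical fact that finite projective planes do not lift
to characteristic zero; compare \cite{V}.

After that we turn to the second map. Bondal and Polishchuk \cite{BP} conjectured
that mutations act transitively on full exceptional collections. Counterexamples
were found by Chang, Haiden and Schroll \cite{CHS} and, among varieties, by
Nordskova \cite{N}. To see that the second map forgets something one needs more,
namely collections which stay inequivalent when autoequivalences are allowed as
well. Proposition \ref{th:finer} gives infinitely many in a single category. Hence
the mutation class distinguishes fibrations which Seidel's invariant does not. On
the other hand, over $\Q$ every full exceptional collection can be reached by Hurwitz
moves in a fibration with twice as many critical points (Corollary \ref{th:stable}).

Two things are not achieved. In characteristic $p$ the image is determined exactly
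only in the ranges given in Theorem \ref{th:main}; in general we place it between
the categories which lift to spectra and those which lift to $\Z$. Also, we give no
bound on the dimension of the fibre in terms of the number of objects.

\section{Mutation}

\sub Fix a field $\K$. An $A_\infty$-category $\A$ with objects $X^1,\dots,X^m$ is
\textbf{directed} if $\hom(X^i,X^k)$ is finite-dimensional for $i<k$, is spanned by
a strict unit for $i=k$, and vanishes for $i>k$. We write $\A\simeq\B$ for a
quasi-isomorphism which respects the numbering. The $X^i$ form the \textbf{standard}
exceptional collection in $D^b(\A)=H^0(\Tw\A)$. Any exceptional collection
$(Y^1,\dots,Y^l)$ there spans a directed subcategory of $\Tw\A$, whose derived
category is the triangulated subcategory $\langle Y^1,\dots,Y^l\rangle$.

Let $T_XY$ be the cone of the evaluation map $\hom(X,Y)\otimes X\to Y$. A
\textbf{mutation} of an exceptional collection is the result of a sequence of moves
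\[
r_i:(\dots,Y^i,Y^{i+1},\dots)\longmapsto(\dots,T_{Y^i}Y^{i+1},Y^i,\dots),
\]
their inverses, and shifts of individual objects. A mutation of $\A$ is a directed
category quasi-isomorphic to one spanned by a mutation of the standard collection.
This agrees with \cite[Definition 5.2]{S1}. We use three standard facts \cite{B}.
\begin{itemize}
\item[(M1)] Moving $Y^{k+1}$ to the left through $Y^k,\dots,Y^i$ turns it into the
object $E$ characterized by an exact triangle $B\to Y^{k+1}\to E\to B[1]$, where
$B\in\langle Y^i,\dots,Y^k\rangle$ and $\Hom^*(Y^j,E)=0$ for $i\le j\le k$.
\item[(M2)] Inverse moves bring any subcollection to the front without changing it.
\item[(M3)] If $\Hom^*(Y^i,Y^{i+1})=0$, then $r_i$ just transposes the two objects.
\end{itemize}

\begin{definition}
$\A$ is a \textbf{minor} of $\B$ if it is quasi-isomorphic to a full subcategory of
a mutation of $\B$.
\end{definition}

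By (M2) one can take that subcategory to consist of the first $m$ objects. It
follows that a minor of a minor is a minor.

A directed category $\A$ amounts to its full subcategory $\A'$ on
$X^1,\dots,X^{m-1}$, together with the right $\A'$-module $N=\hom(-,X^m)$. We write
$\A=\A'[N]$. Modules with finite-dimensional values can be regarded as objects of
$D^b(\A')$, and isomorphic objects give quasi-isomorphic categories $\A'[N]$.

\sub Let $(P,\preceq)$ be a finite poset, numbered in a way compatible with its
order. Its \textbf{incidence category} $\K[P]$ has $\hom(v,w)=\K$ in degree zero if
$v\preceq w$, no other morphisms, and multiplication as composition. Two compatible
numberings differ by transpositions of incomparable neighbours. By (M3) they give
mutations of each other.

\begin{lemma}\label{th:recognize}
Suppose that $P$ has a least element. Let $\A$ be a directed category with objects
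indexed by $P$, such that $\Hom^*(v,w)$ is one-dimensional if $v\preceq w$ and zero
otherwise. Assume that the product $\Hom^*(v,w)\otimes\Hom^*(u,v)\to\Hom^*(u,w)$ is
nonzero whenever $u\prec v\prec w$. Then $\A\simeq\K[P]$ after shifting objects.
\end{lemma}

\begin{proof}
Let $o$ be the least element. Shift the objects so that each $\Hom^*(o,v)$ has a
generator $e_v$ of degree zero, with $e_o$ the identity. For $v\preceq w$ there is a
unique $e_{wv}\in\Hom^*(v,w)$ with $e_{wv}e_v=e_w$, and it has degree zero. Uniqueness
implies $e_{wv}e_{vu}=e_{wu}$. Thus $H(\A)\cong\K[P]$, and the higher products of a
minimal model vanish for degree reasons.
\end{proof}

\section{Spectra}

\sub A \textbf{directed spectral category} $\cS$ is a category enriched in spectra,
with objects $1,\dots,m$, such that $\cS(i,k)$ is a finite spectrum for $i<k$, the
sphere spectrum $\Sph$ for $i=k$, and trivial for $i>k$. We consider these up to
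equivalence. Let $D(\cS)$ be the stable $\infty$-category of right $\cS$-modules
whose values are finite spectra, and let $h_i=\cS(-,i)$.

If $i$ is the largest object at which a module $N$ is nonzero, then the cone of
$N(i)\wedge h_i\to N$ vanishes at $i,\dots,m$. So every $N\in D(\cS)$ is built from
zero by finitely many \textbf{cell attachments} $N'\leadsto\Cone(h_i[j]\to N')$. The
attaching map is an element of $\pi_jN'(i)$. Exceptional collections, mutations,
minors, the facts (M1)--(M3) and the notation $\cS'[N]$ all carry over, with mapping
spectra $\map(X,Y)$ in place of morphism complexes. So do incidence categories, and
$D(\Sph[P])$ is the $\infty$-category of diagrams of finite spectra indexed by
$P^{op}$.

Taking chains with coefficients in a commutative ring $\Lambda$ turns $\cS$ into a
dg category $\Lambda\otimes\cS$ \cite{Sh,T}. There is an exact functor
$Y\mapsto\Lambda\otimes Y$ on modules, and
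\[
\Hom^{-j}(\Lambda\otimes Y,\Lambda\otimes Y')=H_j(\map(Y,Y');\Lambda).
\]
Indeed, this holds for the $h_i$, and hence in general by induction over cells. It
follows that $\K\otimes-$ commutes with mutations and minors. We say that a directed
$A_\infty$-category $\A$ \textbf{lifts to spectra} if $\A\simeq\K\otimes\cS$ for some
$\cS$.

\begin{lemma}\label{th:lift}
A directed $A_\infty$-category $\A$ with $m$ objects lifts to spectra in each of the
following cases:
\begin{itemize}
\item[(i)] $\K=\Q$;
\item[(ii)] $\K=\F_p$ and $m\le3$;
\item[(iii)] $\K=\F_p$, $m\le 2p$, and $\A\simeq\F_p\otimes A$, where $A$ is an
ordinary directed $\Z_{(p)}$-linear category with free morphism modules of finite rank.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Write $\A=\A'[N]$, with $\A'\simeq\Q\otimes\cS'$ by induction. It suffices to lift
$N$ to $D(\cS')$, which we do one cell at a time. If $N'$ has been lifted to
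$\widetilde N'$, the next attaching map is a class in $H_j(\widetilde N'(i);\Q)$. The
rational stable Hurewicz map is an isomorphism, so a nonzero multiple of this class
comes from $\pi_j\widetilde N'(i)$. Passing to that multiple does not change the
rational cone.

(ii) A minimal model consists of at most three graded vector spaces and one bilinear
map, subject to no equations. Lift the vector spaces to wedges of spheres, and the
coefficients of the map to integers.

(iii) Put $\Lambda=\Z_{(p)}$. We show by induction that $A\simeq\Lambda\otimes\cS$
with all $\cS(i,k)$ connective. Write $A=A'[N]$. The canonical surjection
$\bigoplus_iN(i)\otimes h_i\to N$ has a kernel whose values are free, and which
vanishes at the last object in the support of $N$. Hence $N$ has a resolution of
length at most $m-2$ by finite sums of representable modules. It is therefore built
by attaching cells along classes of homological degree $j$ with
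$0\le j\le m-3\le 2p-3$. Now $\pi_k\Sph\otimes\Lambda=0$ for $0<k<2p-3$. So for
any connective spectrum $Y$, the map $\pi_jY\otimes\Lambda\to H_j(Y;\Lambda)$ is onto
when $j\le2p-3$. Proceed as in (i), using multiples prime to $p$. The modules
constructed in this way have connective values.
\end{proof}

\sub The next lemma replaces a diagram of spectra by combinatorial data.

\begin{lemma}\label{th:subcomplexes}
Let $P$ be a finite poset and $N\in D(\Sph[P])$. There is a finite pointed simplicial
complex $U$, covered by pointed subcomplexes $U_v$ with $U_w\subset U_v$ for
$v\preceq w$, such that $v\mapsto\Sigma^\infty U_v$ is equivalent to $N[s]$ for some
$s\in\Z$.
\end{lemma}

\begin{proof}
For $N=0$ take a point. Suppose that $N=\Cone(h_w[j]\to N')$, and that $N'[s]$ is
represented by $(U_v)$. The attaching map is an element of the stable homotopy group
of $U_w$ in degree $j+s$. Joining $U$ and all the $U_v$ with $S^0$ increases $s$ by
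one. After doing this often enough, the element is represented by a pointed map
$g:S^{j+s}\to U_w$, which we may take to be simplicial for some triangulation of the
sphere. Attach the simplicial mapping cone of $g$ to $U$
\cite[proof of Theorem 2C.5]{H}, and include it in $U_v$ exactly when $v\preceq w$.
Since $h_w(v)$ is $\Sph$ for $v\preceq w$ and zero otherwise, the new diagram
represents $N[s]$.
\end{proof}

\begin{theorem}\label{th:minor}
Every directed spectral category is a minor of $\Sph[P]$ for some finite poset $P$
with a least element. Consequently, a directed $A_\infty$-category over $\K$ is a
minor of some $\K[P]$ if and only if it lifts to spectra.
\end{theorem}

\begin{proof}
The second statement follows from the first, because $\K\otimes-$ commutes with
mutation and $\K[P]=\K\otimes\Sph[P]$. We prove the first by induction on the number
$m$ of objects. For $m=1$ take $P$ to be a point.

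Let $\cS'\subset\cS$ be the subcategory on the first $m-1$ objects. By induction it
is spanned by members $Y^1,\dots,Y^{m-1}$ of a mutation $\mathbf Y$ of the standard
collection in some $D(\Sph[P])$. Since
$D(\cS')\simeq\langle Y^1,\dots,Y^{m-1}\rangle$, there is an $N\in D(\Sph[P])$ such
that the $\cS'$-module $i\mapsto\map(Y^i,N)$ is equivalent to $\cS(-,m)$. Apply Lemma
\ref{th:subcomplexes} to $N$.

Let $Q$ be the set of nonempty simplices of $U$, ordered by reverse inclusion. Define
a poset
\[
P'=P\sqcup Q\sqcup\{c\}
\]
by keeping the orders on $P$ and $Q$, making $c$ the greatest element, and declaring
$v\prec\sigma$ when the simplex $\sigma$ lies in $U_v$. This relation is transitive
because the $U_v$ are subcomplexes which decrease with $v$. The least element $o$ of
$P$ remains least, since $U_o=U$. Number $P'$ by listing $P$, then $Q$, then $c$.
Extension by zero identifies $D(\Sph[P])$ with the subcategory of $D(\Sph[P'])$
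generated by the $h_v$, $v\in P$, and is left adjoint to restriction.

In $D(\Sph[P'])$ form
\[
B=\operatorname*{hocolim}_{\sigma\in Q}h_\sigma,\qquad E=\Cone(B\to h_c).
\]
For $x\in P'$ put $Q_x=\{\sigma\in Q:x\preceq\sigma\}$. The functor
$\sigma\mapsto h_\sigma(x)$ is constant with value $\Sph$ on the upward closed set
$Q_x$, and zero elsewhere. Therefore
\[
E(x)=\Cone\bigl(\Sigma^\infty_+|Q_x|\longrightarrow\Sph\bigr),
\]
where $|Q_x|$ is the order complex.

If $x\in Q$, then $Q_x$ has a least element, so $\map(h_x,E)=E(x)=0$. Also, $B$ lies
in the subcategory generated by the $h_\sigma$. By (M1), $E$ is the result of moving
$h_c$ to the left through all the $h_\sigma$.

If $x=v\in P$, then $|Q_v|$ is the barycentric subdivision of $U_v$. The common base
vertex gives $E(v)\simeq(\Sigma^\infty U_v)[1]$, naturally in $v$. So the restriction
of $E$ to $P$ is $N[s+1]$.

Now perform the mutation leading to $\mathbf Y$ on the objects indexed by $P$. We find
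that $(\mathbf Y,E[-s-1],(h_\sigma)_{\sigma\in Q})$ is a mutation of the standard
collection of $P'$. By adjunction, $\map(Y^i,E[-s-1])\simeq\map(Y^i,N)$ as
$\cS'$-modules. Hence the subcollection $(Y^1,\dots,Y^{m-1},E[-s-1])$ spans $\cS$.
\end{proof}

\section{Floer cohomology}

\sub Let $M^{2n}$ be an exact symplectic manifold with contact type boundary,
equipped with a Maslov map (a trivialization of the squared canonical bundle). A
\textbf{configuration} $\tG$ is an ordered family of exact, framed, graded Lagrangian
spheres in $M$. Every configuration is a distinguished basis of vanishing cycles for
an exact Morse fibration over the disc, and Hurwitz moves of a distinguished basis
come from changes of vanishing paths \cite[Section 16]{S2}. We quote two facts about
the directed Fukaya category $\Lag(\tG;\K)$.
\begin{itemize}
\item[(F1)] It is obtained by tensoring with $\K$ from a directed $A_\infty$-category
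over $\Z$, whose morphism complexes are free of finite rank. The structure constants
are signed counts of polygons, defined using Pin structures on the spheres (the
nontrivial one if $n=1$) \cite[Sections 11--12]{S2}.
\item[(F2)] The Hurwitz move $(L_i,L_{i+1})\mapsto(\tau_{L_i}L_{i+1},L_i)$ changes
$\Lag(\tG;\K)$ by $r_i$, and changes of grading shift its objects. This is Seidel's
theorem: see \cite[Lemma 6.3 and Theorem 6.4]{S1} for $\K=\Z/2$, and
\cite[Lemma 5.23 and Corollary 17.17]{S2} in general.
\end{itemize}
Call $\A$ \textbf{geometric} if $\A\simeq\Lag(\tG;\K)$ for some $M$ and $\tG$. By (F2)
and (M2), every minor of $\Lag(\tG;\K)$ is geometric: it comes from the first members
of a configuration Hurwitz equivalent to $\tG$.

\sub We now realize posets, in a way which works in all characteristics.

\begin{prop}\label{th:posets}
Let $P$ be a finite poset with a least element. For every sufficiently large $n$
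there is a simply connected Weinstein domain $M^{2n}$ with $c_1(M)=0$, and a
configuration $\tG$ in it, such that $\Lag(\tG;\K)\simeq\K[P]$ for all $\K$.
\end{prop}

\begin{proof}
Identify $P$ with $\{1,\dots,|P|\}$ by its numbering. A partial order is the
intersection of its linear extensions. So for any large $n\ge2$ there are injective
maps $\pi_1,\dots,\pi_n:P\to\R$ such that $v\prec w$ if and only if
$\pi_a(v)<\pi_a(w)$ for all $a$. We take their values to be generic.

\emph{A model in $\C^n$.} Choose a smooth function $\rho$ which vanishes on
$(-\infty,-1]$, has positive derivative on $(-1,\infty)$, and satisfies $\rho(x)=x$
for $x\ge1$. Let $\gamma_{a,v}\subset T^*\R=\C$ be the graph of
\[
\phi_{a,v}(x)=\pi_a(v)\,\rho(x)-v\,\rho(-x).
\]
The product $K_v=\gamma_{1,v}\times\dots\times\gamma_{n,v}$ is the graph of $df_v$ for
a function $f_v$ on $\R^n$.

Suppose that $v<w$ as integers. If $\pi_a(v)>\pi_a(w)$, then $\phi_{a,w}-\phi_{a,v}$ is
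everywhere negative. Otherwise it has positive derivative and exactly one zero. Hence
$K_v\cap K_w$ is one transverse point if $v\prec w$, and is empty otherwise.

For $u\prec v\prec w$, the curves $\gamma_{a,u},\gamma_{a,v},\gamma_{a,w}$ cross
pairwise once, and by genericity have no common point. They bound exactly one
triangle. As for three straight lines of increasing slope, the cyclic order of its
sides is always the same. Replacing all $f_v$ by $-f_v$ if the sign conventions
require it, we may assume that this is the order used in the product
\begin{equation}\label{eq:product}
CF(K_v,K_w)\otimes CF(K_u,K_v)\longrightarrow CF(K_u,K_w).
\end{equation}
By the argument principle, a holomorphic triangle in $\C$ with these boundary
conditions and corners is the Riemann map onto that triangle. It is regular of index
zero \cite[Section 13]{S2}. Taking products, exactly one holomorphic triangle in
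$\C^n$ contributes to \eqref{eq:product}, and it is regular.

\emph{Closing up.} The $C^1$ functions
\[
g_v(x)=\tfrac12\sum_a\bigl(\pi_a(v)\max(x_a,0)^2+v\min(x_a,0)^2\bigr)
\]
are homogeneous of degree two. Both $f_v-g_v$ and its derivative are bounded (if the
$f_v$ were negated above, negate the $g_v$ too). There is a $\kappa>0$ with
$|dg_v-dg_w|\ge\kappa|x|$ for all $v\ne w$. Choose $\hat g_v$ homogeneous of degree
two, smooth away from the origin, and $\epsilon$-close to $g_v$ in $C^1$ on the unit
sphere. Take a cutoff function $\chi$ equal to $0$ on $[0,1]$ and to $1$ on
$[2,\infty)$, and set
\[
\hat f_v=f_v+\chi(|x|/R)\,(\hat g_v-f_v).
\]
For $|x|\ge R\ge1$ we have $|d\hat f_v-dg_v|\le C(\epsilon|x|+1)$, with $C$ independent
of $\epsilon$ and $R$. So for small $\epsilon$ and large $R$, the graphs of the
$d\hat f_v$ are pairwise disjoint over $|x|\ge R$. They agree with the $K_v$ over
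$|x|\le R$, and are conical over $|x|\ge2R$.

These graphs meet a sufficiently large ball in Lagrangian discs with disjoint
Legendrian boundaries. Attach a Weinstein $n$-handle \cite{W} along each boundary,
and call the result $M$. Each disc joins with the core of its handle to form a framed
Lagrangian sphere $L_v$. The manifold $M$ is homotopy equivalent to a wedge of these
spheres, and $TM|L_v\cong TS^n\otimes\C$ is stably trivial. Hence $M$ is simply
connected, $c_1(M)=0$, and the $L_v$ are exact and admit gradings.

\emph{Confining the triangles.} Use an almost complex structure which is standard on
the ball of radius $R$. For $u\prec v\prec w$, all triangles with boundary on
$L_u,L_v,L_w$ and the prescribed corners have the same area, by exactness. That area
is the one of the product triangle found above, so it does not depend on $R$.

The $K_v$ have uniformly bounded geometry, and are at distance at least $1$ from each
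other outside a fixed compact set. The monotonicity lemma
\cite[Propositions 4.3.1 and 4.7.2]{Si} therefore gives a lower bound, independent of
$R$, for the area of a holomorphic triangle in the unit ball around any of its points
which lies well outside that set and within radius $R-1$. The triangle is connected
and its corners are fixed. So it stays in a ball of radius $R_0$ independent of $R$,
provided that $R>R_0+1$. For such $R$ the only triangle is the one in the model, and
the product is $\pm1$ on generators. Lemma \ref{th:recognize} completes the proof.
\end{proof}

\sub In characteristic zero there is also an algebraic source of posets. Give the
cube $\{0,1\}^{n+1}$ the product order.

\begin{prop}\label{th:fermat}
Suppose that $\K$ has characteristic zero and $n\ge1$. A Morsification of
$z_0^3+\dots+z_n^3$ has a graded distinguished basis whose directed Fukaya category
is $\K[\{0,1\}^{n+1}]$.
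\end{prop}

\begin{proof}
Futaki and Ueda \cite[Theorem 1.1]{FU} construct a distinguished basis whose directed
category over $\C$ is quasi-isomorphic to the $(n+1)$-fold tensor power of the
category with two objects and one morphism, of degree one, between them. Thus the
hypotheses of Lemma \ref{th:recognize} hold over $\C$. They are insensitive to field
extension, so by (F1) they hold over $\Q$ and over $\K$.
\end{proof}

\section{Fukaya categories}

\sub We can now describe the image of the first map in \eqref{eq:maps}. By (F2), a
mutation class belongs to that image exactly when its members are geometric.

\begin{theorem}\label{th:main}
Let $\A$ be a directed $A_\infty$-category over $\K$ with $m$ objects.
\begin{itemize}
\item[(a)] If $\A$ lifts to spectra, it is geometric. The fibre can be taken to be a
simply connected Weinstein domain of any sufficiently large dimension $2n$.
\item[(b)] If $\K$ has characteristic zero, $\A$ is geometric if and only if
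$\A\simeq\K\otimes_\Q\A_\Q$ for some directed $\A_\Q$ over $\Q$. In that case, for every
sufficiently large $n$, it is the directed Fukaya category of the first $m$ members of
a graded distinguished basis of $z_0^3+\dots+z_n^3$.
\item[(c)] If $\K=\F_p$ and $m\le3$, then $\A$ is geometric. For every prime $p$ and
every $m\ge4$ there is an $\A$ over $\F_p$ which is not geometric.
\item[(d)] Suppose that $\K=\F_p$, $m\le2p$, and $H(\A)$ is concentrated in degree
zero. Then $\A$ is geometric if and only if $H(\A)$ is the reduction of a directed
$\Z_{(p)}$-linear category with free morphism modules of finite rank.
\end{itemize}
\end{theorem}

\begin{proof}
(a) By Theorem \ref{th:minor}, $\A$ is a minor of some $\K[P]$, where $P$ has a least
element. Apply Proposition \ref{th:posets} and (F2).

(b) Necessity is (F1). Conversely, $\A$ lifts to spectra by Lemma \ref{th:lift}(i), so
it is a minor of some $\K[P]$. Sending $v$ to the indicator function of
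$\{u:u\preceq v\}$ makes $P$ a full subposet of $\{0,1\}^{n+1}$ whenever $n+1\ge|P|$.
Hence $\A$ is a minor of $\K[\{0,1\}^{n+1}]$. Apply Proposition \ref{th:fermat} and
(F2).

The positive statements in (c) and (d) follow from (a) and Lemma \ref{th:lift}(ii),
(iii); in (d), $\A\simeq H(\A)$ for degree reasons. For the rest we use the following
observation.
\begin{quote}
If $\A$ is geometric over $\F_p$ and $H(\A)$ is concentrated in even degrees, then
$H(\A)\cong\F_p\otimes\widehat H$ for a graded directed $\Z_{(p)}$-linear category
$\widehat H$ with free morphism modules of finite rank.
\end{quote}
To see this, let $\widehat H$ be the cohomology of the category in (F1) with
coefficients in $\Z_{(p)}$. Torsion in $\widehat H$ would contribute to $H(\A)$ in two
consecutive degrees. So there is none, and the universal coefficient theorem applies.
This finishes the proof of (d).

It remains to give the examples in (c). A full subcategory of a geometric category is
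geometric, so it suffices to treat $m=4$ and then add objects orthogonal to all
others. Put $\nu=p^2+p+1$. Let $\xi_1,\dots,\xi_\nu\in\F_p^3$ represent the points of
the projective plane, and let $\ell_1,\dots,\ell_\nu$ be linear forms representing its
lines. Put $\alpha_i=2i$ and $\beta_j=2(\nu+1)j$. The numbers $\beta_j-\alpha_i$ are
then pairwise distinct. Define $\A$ by the following morphism spaces:
\[
\begin{array}{lll}
\hom(X^1,X^2): & \text{basis } x_i & \text{in degree }\alpha_i,\\
\hom(X^2,X^3): & \text{basis } y_i & \text{in degree }-\alpha_i,\\
\hom(X^3,X^4): & \text{basis } z_j & \text{in degree }\beta_j,\\
\hom(X^1,X^3): & \F_p^3 & \text{in degree }0,\\
\hom(X^2,X^4): & \text{basis } t_{ij},\text{ where }\ell_j(\xi_i)\neq0,
 & \text{in degree }\beta_j-\alpha_i,\\
\hom(X^1,X^4): & \text{basis } w_j & \text{in degree }\beta_j.
\end{array}
\]
Set $t_{ij}=0$ when $\ell_j(\xi_i)=0$. The only operation is the product, given by
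\[
y_ix_k=\delta_{ik}\xi_i,\qquad z_j\xi=\ell_j(\xi)w_j,\qquad
z_jy_i=t_{ij},\qquad t_{ij}x_k=\delta_{ik}\ell_j(\xi_i)w_j .
\]
This preserves degrees and is associative.

Suppose that $\A$ is geometric. Choose homogeneous lifts
$\hat x_i,\hat y_i,\hat z_j,\hat w_j$ to $\widehat H$. They define vectors
$\hat\xi_i=\hat y_i\hat x_i$ in $\widehat H(X^1,X^3)\cong\Z_{(p)}^3$, and linear forms
$\hat\ell_j$ by $\hat z_j\xi=\hat\ell_j(\xi)\hat w_j$. These reduce to $\xi_i$ and
$\ell_j$. If $\ell_j(\xi_i)=0$, then $\widehat H(X^2,X^4)$ vanishes in degree
$\beta_j-\alpha_i$. So $\hat z_j\hat y_i=0$, and by associativity
$\hat\ell_j(\hat\xi_i)=0$.

The $\hat\xi_i$ therefore give distinct points of the real projective plane, not all
collinear, such that the line through any two of them contains at least $p+1\ge3$ of
them. This contradicts the Sylvester--Gallai theorem.
\end{proof}

\begin{remark}
By (b), the derived category of any smooth projective variety over $\Q$ with a full
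exceptional collection is $D^b\Lag(\tG;\Q)$ for some $\tG$. This is a weak form of
homological mirror symmetry: the fibration need not be the expected mirror, and its
dimension may be much larger.
\end{remark}

\sub The theorem gives a converse to the invariance of the derived category
\cite[Corollary 6.5]{S1}, at the price of adding critical points.

\begin{corollary}\label{th:stable}
Let $\A$ be a directed $A_\infty$-category over $\Q$ with $m$ objects, and let
$\mathbf Y=(Y^1,\dots,Y^m)$ be any full exceptional collection in $D^b(\A)$. There is a
configuration $\tG$ of $2m$ spheres whose first $m$ members have directed category
$\A$, with the following property. After suitable Hurwitz moves and shifts, the first
$m$ members represent $Y^1,\dots,Y^m\in D^b(\A)\subset D^b\Lag(\tG;\Q)$.
\end{corollary}

\begin{proof}
Take a dg model of $\A$, with standard collection $\mathbf X$, and tensor it with the
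incidence category of a two-element chain. In the derived category of the chain there
is an exact triangle $e_1\to e_2\to e_3\to e_1[1]$, where $e_1,e_2$ are the standard
objects, and $\Hom^*(e_1,e_3)=\Hom^*(e_3,e_2)=\Hom^*(e_2,e_1)=0$. The collection
$(\mathbf X\otimes e_1,\mathbf Y\otimes e_2)$ is full and exceptional. Move the second
block to the left through the first, three times in succession. By (M1), the results
are
\[
(\mathbf Y\otimes e_3,\mathbf X\otimes e_1),\qquad
(\mathbf X\otimes e_2,\mathbf Y\otimes e_3),\qquad
(\mathbf Y\otimes e_1[1],\mathbf X\otimes e_2).
\]
Realize the directed category of $(\mathbf X\otimes e_1,\mathbf Y\otimes e_2)$ by
Theorem \ref{th:main}(b), and apply (F2).
\end{proof}

\sub We end with an example showing that, when the number of critical points is
fixed, the mutation class contains more information than the derived category. The
field $\K$ is arbitrary.

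In the dg category of pairs of finite complexes of vector spaces, let
$V_d=(\K,\K[-d])$. Let $\A(d_1,\dots,d_m)$ be the directed category formed from
$V_{d_1},\dots,V_{d_m}$. For $i<j$, the space $\hom(X^i,X^j)$ has a basis $a,b$, in
degrees $0$ and $d_j-d_i$. The compositions are $aa=a$, $bb=b$ and $ab=ba=0$. Put
$\A_k=\A(0,0,0,0,k)$.

\begin{prop}\label{th:finer}
The categories $\A_0,\A_2,\A_4,\dots$ have equivalent derived categories, and no two
of them are mutations of each other. The full exceptional collections in $D^b(\A_0)$
form infinitely many orbits under mutations and autoequivalences together.

Moreover, for any $l$ there are $l$ configurations of five spheres in one simply
connected $M$ which have equivalent derived directed Fukaya categories, but which are
pairwise not Hurwitz equivalent, even up to symplectic automorphisms of $M$.
\end{prop}

\begin{proof}
\emph{Mutation classes.} We claim that, up to a shift, $r_i$ replaces $(d_i,d_{i+1})$
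by $(2d_i-d_{i+1},d_i)$. Let $F$ be the tautological functor from
$\Tw\A(d_1,\dots,d_m)$ to pairs of complexes. With $\delta=d_{i+1}-d_i$, the new object
is
\[
Z=\Cone\bigl(X^i\oplus X^i[-\delta]\xrightarrow{(a,b)}X^{i+1}\bigr),
\]
and $F(Z)\simeq(\K[1-\delta],\K[1-d_i])=V_{2d_i-d_{i+1}}[1-\delta]$.

By the five lemma, $F$ is bijective on $\Hom^*(X^j,Z)$ for $j<i$, and on
$\Hom^*(Z,X^j)$ for $j>i+1$. The space $\Hom^*(Z,X^i)$ has a basis given by the
projections from $Z$ to $X^i[1]$ and to $X^i[1-\delta]$. After applying $F$, the first
is nonzero only on the second member of the pair, and the second is nonzero only on
the first. So $F$ is bijective there too, which proves the claim.

The substitution is invertible, so inverse moves also stay within this family. It
preserves the greatest common divisor of the numbers $d_j-d_i$. That divisor can be
read off from graded morphism spaces, because $|d_j-d_i|$ is the distance between the
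two degrees occurring in $\Hom^*(X^i,X^j)$. It is therefore unchanged by shifts and
by exact autoequivalences. For $\A_k$ it equals $|k|$.

\emph{Derived categories.} Let $\B=\A(0,0,0,0)$. Let $N_a$ be the right $\B$-module
with value $\K$ at each object, on which $a$ acts by $1$ and $b$ by $0$. Define $N_b$
symmetrically. Then $\A_k=\B[N_a\oplus N_b[-k]]$. Evaluating at each object shows that
\begin{equation}\label{eq:resolution}
0\to h_1\xrightarrow{\,b\,}h_2\xrightarrow{\,a\,}h_3\xrightarrow{\,b\,}h_4\to N_a\to0
\end{equation}
is exact, where the $h_i$ are the representable modules. Mapping this resolution to
$N_a$, or to $N_b$, gives a complex of four copies of $\K$ with differentials $0,1,0$,
respectively $1,0,1$. Hence $\Hom^*(N_a,N_a)=\K\oplus\K[-3]$ and $\Hom^*(N_a,N_b)=0$.

The Serre functor takes $h_i$ to $\hom(X^i,-)^\vee$. It carries the resolution
\eqref{eq:resolution} to the dual of the corresponding resolution over
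$\B^{op}\cong\B$, and so takes $N_a$ to $N_a[3]$. Thus $N_a$ is a $3$-spherical object.
Its twist $T=T_{N_a}$ is a quasi-equivalence of $\Tw\B$
(see \cite{ST} and \cite[Lemma 5.11]{S2}), with $TN_a\cong N_a[-2]$ and $TN_b\cong N_b$.

It follows that $(TX^1,\dots,TX^4,X^5)$ is a full exceptional collection in
$D^b(\A_k)$. Its directed category is $\B[N]$, where
\[
N=T^{-1}(N_a\oplus N_b[-k])\cong(N_a\oplus N_b[-k-2])[2].
\]
Up to a shift this is $\A_{k+2}$, so $D^b(\A_k)\cong D^b(\A_{k+2})$.

\emph{Realization.} Replacing $\K$ by $\Sph$ in the definition of $V_d$ lifts each
$\A_k$ to spectra. Apply Theorem \ref{th:main}(a) to the orthogonal sum of
$\A_0,\A_2,\dots,\A_{2l-2}$, and split the resulting configuration into $l$ parts. Since
$M$ is simply connected, its symplectic automorphisms admit gradings, and so preserve
directed Fukaya categories up to shifts. By (F2), the parts are pairwise inequivalent.
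\end{proof}

The category $D^b(\A_0)$ is one of the genus two examples of \cite{CHS}. The derived
equivalences above can also be understood through the classification of line fields
in \cite{LP}, and a pair of orthogonal spherical objects plays a similar role in
\cite{N}. The additional ingredient here is the greatest common divisor, which
survives all autoequivalences.

\end{document}
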